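\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\p}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ran}{\operatorname{Ran}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Filament clusters and the logarithmic $n$-body problem]{Ginzburg-Landau Filament Clusters and the Logarithmic $n$-Body Problem}
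\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Clusters of nearly parallel vortex filaments in the $3D$ Ginzburg-Landau equations are expected to obey the planar $n$-body system with logarithmic potential. This was known for local minimizers and for certain helices. We establish the correspondence with no assumption of stability or symmetry, for filaments of both signs. A collision-free family of curves is a limit of Ginzburg-Landau filaments if and only if it solves the system. Every nondegenerate periodic or relative periodic orbit produces entire solutions in $\R^3$. In a closed Riemannian $3$-manifold, every nondegenerate null-homologous solution of the analogous system along closed geodesics is realized. In each case the zero set of the solution we construct consists of smooth curves, which we locate in $C^1$.
\end{abstract}

\maketitle

\section{Introduction}

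Let $u$ be a complex-valued map on a three-dimensional domain or manifold, and let $\ep>0$. The Ginzburg-Landau energy has density
\[
e_\ep(u):=\frac12|\nabla u|^2+\frac1{4\ep^2}(1-|u|^2)^2,
\]
and its critical points solve
\begin{equation}\label{GL}
\Delta u+\ep^{-2}(1-|u|^2)u=0 .
\end{equation}
When the energy is of order $|\log\ep|$, the vortex filaments of solutions converge to geodesic networks \cite{BBO,PS}. Several filaments may collapse onto one limiting curve, and this paper is about the inner structure of such a cluster.

Write points of $\R^3$ as $(x,z)\in\C\times\R$, and set
\[
L:=|\log\ep|,\qquad h:=L^{-1/2}.
\]
Suppose that $n$ filaments of degrees $d_j=\pm1$ follow the curves $z\mapsto(hf_j(z),z)$. Then $f=(f_1,\dots,f_n)$ is expected to be a critical point of
\[
G_0(f)=\pi\int\Big(\frac12\sum_j|f_j'|^2-\sum_{j\ne k}d_jd_k\log|f_j-f_k|\Big)dz,
\]
that is, a solution of\footnote{The factor $2$ appears because the sum in $G_0$ is over ordered pairs.}
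\begin{equation}\label{nbody}
f_j''+2\sum_{k\ne j}d_jd_k\frac{f_j-f_k}{|f_j-f_k|^2}=0,\qquad j=1,\dots,n.
\end{equation}
This is the planar $n$-body problem with logarithmic potential, and also the stationary form of the filament model of Klein, Majda and Damodaran \cite{KMD}.

The functional $G_0$ was identified by del Pino and Kowalczyk \cite{DK}. For $d_j=1$, Contreras and Jerrard \cite{CJ} obtained it as a $\Gamma$-limit, and so produced solutions of \eqref{GL} from minimizers and strict local minimizers of $G_0$. They pointed to a correspondence between general, possibly unstable, solutions of \eqref{GL} and \eqref{nbody} as a further goal. D\'avila, del Pino, Medina and Rodiac \cite{DDMR} then realized the uniformly rotating regular polygons, using screw symmetry to reduce \eqref{GL} to a planar problem. Here we treat general collision-free solutions.

\subsection{Solutions with prescribed filaments}

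Let $I$ be an open interval and let $f:I\to\C^n$ be continuous and \emph{collision-free}, meaning that $f_j(z)\neq f_k(z)$ for $j\ne k$. Let $\omega\subset\C$ be a neighborhood of $0$. Consider a sequence of solutions $u_\ep$ of \eqref{GL}, with $\ep\to0$, whose domains eventually contain each compact subset of $\omega\times I$. We say that $(u_\ep)$ \emph{clusters along} $f$ if
\begin{enumerate}
\item[(C1)] $|u_\ep(hx,z)|\to1$ locally uniformly off the graphs of the $f_j$, and on each small circle about $f_j(z)$ the map $x\mapsto u_\ep(hx,z)$ eventually has degree $d_j$;
\item[(C2)] $L^{-1}e_\ep(u_\ep)$ converges, as a measure on $\omega\times I$, to $n\pi$ times length on $\{0\}\times I$.
\end{enumerate}
Note that (C2) involves only the leading order of the energy.

\begin{theorem}\label{T.local}
Some sequence of solutions of \eqref{GL} clusters along $f$ if and only if $f$ is a smooth solution of \eqref{nbody}. In that case the solutions can be chosen so that, over each compact subinterval of $I$, the zero set of $u_\ep$ consists of exactly $n$ smooth curves $(hf_{\ep,j}(z),z)$, with $f_\ep\to f$ in $C^1$.
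\end{theorem}

Our second result concerns entire solutions. A solution $f:\R\to\C^n$ of \eqref{nbody} is \emph{relative periodic} if
\begin{equation}\label{relper}
f_j(z+\ell)=e^{i\alpha}f_{\varsigma(j)}(z)
\end{equation}
for some $\ell>0$, some $\alpha\in\R$, and a permutation $\varsigma$ that preserves the degrees. We call it \emph{nondegenerate} if all solutions of the linearized system satisfying \eqref{relper} come from symmetries. That is, they are spanned by $f'$, $if$ and, when $e^{i\alpha}=1$, the constants $(c,\dots,c)$. Let $w$ be the radial profile of the planar vortex of degree one.

\begin{theorem}\label{T.entire}
Let $f$ be a collision-free, nondegenerate, relative periodic solution of \eqref{nbody}, and let $\bar d=\sum_j d_j$. For every small $\ep$ there is a solution $u_\ep:\R^3\to\C$ of \eqref{GL} such that
\[
u_\ep(e^{i\alpha}x,z+\ell)=e^{i\bar d\alpha}u_\ep(x,z),\qquad |u_\ep|\to1\ \text{ as }|x|\to\infty .
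\]
Its zero set $\Gamma_\ep$ consists of exactly $n$ smooth curves $(hf_{\ep,j}(z),z)$, of degrees $d_j$, and
\[
\|f_\ep-f\|_{C^1}\le Ch,\qquad \big\||u_\ep|-w(\dist(\cdot,\Gamma_\ep)/\ep)\big\|_{L^\infty}\le C\ep^{1/3}.
\]
\end{theorem}

Already for $n=2$ this gives new solutions. The theorem applies to all noncircular collision-free two-body orbits apart from a discrete set of shapes, see Example \ref{ex1}. The distance between the resulting filaments oscillates, so they are not helices.

\subsection{Some definitions and notation}\label{S.def}

We treat two kinds of ambient space together:
\begin{enumerate}
\item[(i)] $M$ is a closed, connected, oriented Riemannian $3$-manifold, and $\Lambda\subset M$ is a finite union of disjoint, oriented, simple closed geodesics;
\item[(ii)] $M$ is the quotient of $\R^3$ by $(x,z)\mapsto(e^{i\alpha}x,z+\ell)$, and $\Lambda$ is the axis.
\end{enumerate}
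Let $\mathbf t$ be the unit tangent of $\Lambda$. Its normal bundle has the complex structure $if=\mathbf t\times f$ and a covariant derivative $D$. We write $D^2f+\mathcal Rf$ for the Jacobi operator.

Let $\Sigma\to\Lambda$, $s\mapsto z(s)$, be a finite covering, parametrized by arclength, and let $d:\Sigma\to\{\pm1\}$ be locally constant. We write $s'\sim s$ if $s'\ne s$ and $z(s')=z(s)$. A \emph{configuration} assigns to each $s\in\Sigma$ a normal vector $f(s)$ at $z(s)$, with $f(s')\neq f(s)$ whenever $s'\sim s$. We set
\begin{equation}\label{F.def}
\F(f):=D^2f+\mathcal Rf+2\sum_{s'\sim s}d(s)d(s')\frac{f(s)-f(s')}{|f(s)-f(s')|^2}.
\end{equation}

In case (ii), $\F(f)=0$ is the system \eqref{nbody}, \eqref{relper}. There, a complex-valued map on $M$ will mean a map on $\R^3$ with the equivariance in Theorem \ref{T.entire}, and integrals are taken over one period. In case (i) we always assume that the cycle carried by $\Sigma$, with multiplicity $d$, vanishes in $H_1(M;\Z)$. This is necessary, since a regular zero set of a map $M\to\C$ bounds a surface.

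\begin{definition}\label{D.real}
A family $(u_\ep)$ \emph{realizes} the configuration $f$ if, for small $\ep$:
\begin{enumerate}
\item[(R1)] its zero set is $\Gamma_\ep=\{\exp_{z(s)}(hf_\ep(s)):s\in\Sigma\}$ with $\|f_\ep-f\|_{C^1}\le Ch$, and along $\Gamma_\ep$ the differential of $u_\ep$ has rank two and the degree is $d(s)$;
\item[(R2)] $\big||u_\ep|-w(\dist(\cdot,\Gamma_\ep)/\ep)\big|\le C\ep^{1/3}$ everywhere;
\item[(R3)] $L^{-1}e_\ep(u_\ep)$ converges to $\pi$ times length on $\Lambda$, counted with the number of sheets of $\Sigma$.
\end{enumerate}
\end{definition}

Constants $c,C$ do not depend on $\ep$. We write $a\lesssim b$ to mean $a\le CL^Cb$. The real inner product on $\C$ is $\la\cdot,\cdot\ra$, or a dot for vectors.

\subsection{Clusters along closed geodesics}

\begin{theorem}\label{T.closed}
In case (i), let $f$ be a smooth configuration such that $\F(f)=0$ and the linearization of $\F$ at $f$ is injective. Then $f$ is realized by solutions $u_\ep:M\to\C$ of \eqref{GL}.
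\end{theorem}

For $\Sigma=\Lambda$ and $f=0$ the hypothesis says that the geodesics are nondegenerate. Solutions that concentrate on such geodesics were found variationally by Colinet, Jerrard and Sternberg \cite{CJS} and, in all dimensions, by De Philippis and Pigati \cite{DP}. In this case Theorem \ref{T.closed} adds a description of the zero set and of the profile, like the one given by Pacard and Ritor\'e \cite{PRit} for the Allen-Cahn equation. With several sheets, it is a codimension two counterpart of the theorem of del Pino, Kowalczyk, Wei and Yang \cite{dPKWY} on clustered interfaces. The system $\F(f)=0$ takes the place of their Jacobi-Toda system. Examples with every multiplicity are given in Appendix \ref{App}.

Gluing in codimension two has been carried out for the self-dual magnetic equations \cite{BdP}, whose vortices are exponentially localized. For \eqref{GL} it is classical in the plane \cite{PR,DKM}. For filaments in the time-dependent Gross-Pitaevskii equation see \cite{JSm,dPJMW}. We do not treat collisions, and we make no claim about the uniqueness or the Morse index of our solutions.

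\subsection{Outline of the paper}

Measure lengths in units of $\ep$. The product of planar vortices placed along the curves $hf_j$ then solves \eqref{GL} only up to an error of size $1/L$, while the forces that locate the filaments have size $\ep L^{1/2}$. This mismatch is the main difficulty in \cite{DDMR}. We deal with it as follows.

\medskip
{\bf An error that is a power of $\ep$.} We take as phase the exact Biot-Savart phase of the curves, which is the three-dimensional form of the canonical harmonic map of \cite{BBH}. In Sections \ref{S.field} and \ref{S.ansatz} we show that the error is then $\lesssim\ep^{1/2}$ in $L^2$ of the \emph{whole} rescaled manifold. So we can work in the energy space and ignore powers of $L$.

\medskip
{\bf A frequency cutoff and a weak penalty.} We allow only curves with frequencies up to $\ep^{\delta}$. This avoids any loss of derivatives, much as the smoothing in \cite{Pac} does. Instead of imposing orthogonality to the translation modes, we penalize them with a constant $\kappa^2$, where $\kappa\ll\ep^\delta$. The penalized operator is coercive (Section \ref{S.linear}). The gap between the two scales makes the force exerted by the correction smaller than the main force by a power of $\ep$.

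\medskip
{\bf The reduced problem.} What remains is a finite-dimensional perturbation of $\F(f)=0$. We solve it in Section \ref{S.glue} by Brouwer's theorem, allowing a forcing term that accounts for the cokernel. In Section \ref{S.exist} the forcing is either moved outside the region of interest or shown to vanish.

\medskip
{\bf The converse.} Section \ref{S.conv} derives \eqref{nbody} from the stress-energy tensor, in the spirit of \cite[Chapter VII]{BBH}. The test field is chosen so that the slope of the filaments never has to be estimated.

\section{Preliminaries}\label{S.prelim}

For $d=\pm1$ and $\xi=re^{i\vartheta}$, let $W(\xi)=w(r)e^{id\vartheta}$ be the planar vortex, which solves \eqref{GL} with $\ep=1$. It is smooth, $w'>0$ on $[0,\infty)$, and as $r\to\infty$
\[
w=1-\tfrac12r^{-2}+O(r^{-4}),\qquad w'=O(r^{-3}),\qquad w''=O(r^{-4}),
\]
see \cite{HH,PR}. The linearized operator $\mathcal L\Phi=-\Delta\Phi-(1-w^2)\Phi+2\la W,\Phi\ra W$ annihilates $iW,\p_1W,\p_2W$. We use the theorem of del Pino, Felmer and Kowalczyk \cite[Theorem 1.1]{DFK}: if
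\begin{equation}\label{DFKspace}
\int_{\R^2}|\nabla\Phi|^2+(1-w^2)|\Phi|^2+\la W,\Phi\ra^2<\infty,
\end{equation}
then the quadratic form of $\mathcal L$ is nonnegative at $\Phi$, and it vanishes only on the span of $\p_1W,\p_2W$.

Fix a smooth cutoff $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $U=\rho e^{i\theta}$ be either $W$ or the approximate solution of Section \ref{S.ansatz}, and let $r$ be the distance to its zero set. In both cases $|\nabla\theta|\le C/r$ and $|1-\rho|\le C/r^2$.

Perturbations of $U$ will be additive near the cores and multiplicative elsewhere, as in \cite{DKM}. Given a large constant $R_1$, we split $\Phi$ as
\begin{equation}\label{split}
\Phi=\vp+i\beta U,\qquad \beta=\beta(\Phi):=(1-\chi(r/R_1))\operatorname{Im}(\Phi/U),
\end{equation}
and we define
\begin{align*}
\mathsf n(\Phi)&:=|\nabla\beta|^2+|\nabla\vp|^2+|\vp|^2,\\
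q_U(\Phi)&:=|\nabla\vp+iU\nabla\beta|^2+2\la\nabla U,i\vp\ra\cdot\nabla\beta-(1-\rho^2)|\vp|^2+2\la U,\vp\ra^2 .
\end{align*}
Thus $q_U$ is the second derivative at $t=0$ of $e_1(e^{it\beta}(U+t\vp))$. We write $q_U(\Phi,\Psi)$ for the associated bilinear form. For $r\ge2R_1$ we have $\vp=\eta e^{i\theta}$ with $\eta$ real, and
\[
q_U=|\nabla\eta|^2+|\eta\nabla\theta+\rho\nabla\beta|^2+2\rho\eta\nabla\theta\cdot\nabla\beta+(3\rho^2-1)\eta^2 .
\]
We may therefore fix $R_1\geq2$, independent of $\ep$, so that
\begin{equation}\label{outer}
q_U(\Phi)\ge c\,\mathsf n(\Phi)\qquad\text{for }r\ge2R_1 .
\end{equation}
Compactly supported maps are dense among those with $\int\mathsf n<\infty$, both in $\R^2$ and in case (ii). To see this, truncate $\beta$ and use a logarithmic cutoff.

For $\Phi$ defined on the unit disc, let $\tau_0\in\R$ and $\tau\in\R^2=\C$ be the coefficients for which
\[
\Phi^\perp:=\Phi-\tau_0\,iW-\tau\cdot\nabla W
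\]
is orthogonal to $iW,\p_1W,\p_2W$ in $L^2(\chi(2r)d\xi)$. We need a version of nondegeneracy on discs, without boundary conditions.

\begin{lemma}\label{L.2d}
For all large $R$ and all $\Phi\in H^1(B_R;\C)$,
\[
\int_{B_R}q_W(\Phi)\ge c\int_{B_R}\mathsf n(\Phi^\perp)-CR^{-2}|\tau|^2 .
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} Since $W$ is a critical point, $\int q_W(\Phi,\Psi)=\int\la\mathcal L\Phi,\Psi\ra$ for compactly supported $\Psi$. By density, $\int_{\R^2}q_W\ge0$ on the space $\{\int\mathsf n<\infty\}$, and $iW,\p_1W,\p_2W$ are null vectors.

There are no others. Indeed, a null vector solves $\mathcal L\Phi=0$. Write it as $\Phi_0+\Phi_1$, where $\Phi_0=W(a(r)+ib(r))$ is its average under $\Phi\mapsto e^{-idt}\Phi(e^{it}\cdot)$. Both parts solve the same equation. The function $\beta(\Phi_1)$ has mean zero on circles, so $\Phi_1$ satisfies \eqref{DFKspace} and lies in the span of $\p_1W,\p_2W$. The functions $a,b$ are regular at $0$ and satisfy $(rw^2b')'=0$ and $(rw^2a')'=2rw^4a$. Hence $b$ is constant and $|a|$ is nondecreasing. As $a\in L^2(\R^2)$, we get $a=0$.

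{\bf Step 2.} We prove the lemma when $\Phi=\Phi^\perp$. If it fails, there are $R_k\to\infty$ and $\Phi_k=\Phi_k^\perp$ with $\int_{B_{R_k}}\mathsf n(\Phi_k)=1$ and $\int_{B_{R_k}}q_W(\Phi_k)\le o(1)$. By \eqref{split} and \eqref{outer},
\[
q_W(\Phi)\ge c\,\mathsf n(\Phi)-C{\bf 1}_{r\le2R_1}|\Phi|^2 .
\]
So a subsequence converges weakly in $H^1_{loc}$ to some $\Phi=\Phi^\perp\ne0$. Lower semicontinuity gives $\int\mathsf n(\Phi)\le1$ and $\int q_W(\Phi)\le0$, which contradicts Step 1.

{\bf Step 3.} In general let $\Psi=\Phi-\Phi^\perp$. Then $\int_{\R^2\setminus B_R}\mathsf n(\Psi)\le CR^{-2}|\tau|^2$. Extend $\Phi^\perp$ to $\R^2$, by reflecting $\beta$ and by reflecting and cutting off $\eta$, so that $\int\mathsf n$ grows by a bounded factor. As $\Psi$ is a null vector, the integrals of $q_W(\Psi,\Phi^\perp)$ and $q_W(\Psi)$ over $B_R$ equal minus their integrals over the complement. They are therefore bounded by $CR^{-1}|\tau|(\int_{B_R}\mathsf n(\Phi^\perp))^{1/2}$ and $CR^{-2}|\tau|^2$. Step 2 and Young's inequality finish the proof.
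\end{proof}

\section{The field induced by a cluster}\label{S.field}

\subsection{Admissible curves}
Fix a smooth configuration $f_*$, not necessarily a solution. Fix also a smooth oriented orthonormal normal frame along $\Lambda$. It gives Fermi coordinates $(x,z)$ near $\Lambda$ and identifies configurations with functions $\Sigma\to\C$. Let
\[
\delta:=\tfrac1{30},\qquad K:=\ep^{\delta-1},
\]
and let $P$ be the projection of $L^2(\Sigma;\C)$ onto the Fourier modes $e^{i\mu s}$ with $|\mu|\le K$. For a small fixed $r_*$, set
\[
\A:=\{f\in\Ran P:\|f-f_*\|_{H^2}\le r_*\}.
\]
All estimates below are uniform for $f\in\A$. Such an $f$ satisfies
\begin{equation}\label{fbounds}
\|f\|_{C^1}+\|f''\|_{L^2}\le C,\qquad\|f''\|_{L^\infty}\le CK^{1/2},\qquad|f(s)-f(s')|\ge c\ \text{ for }s'\sim s .
\end{equation}

Let $\gamma(s)=\exp_{z(s)}(hf(s))$ and $\Gamma=\gamma(\Sigma)$, and write $r=\dist(\cdot,\Gamma)$. The speed of $\gamma$ is $v=1+O(h^2)$. Applying Gram-Schmidt to $\gamma',\p_{x_1},\p_{x_2}$ gives a normal frame along $\gamma$ with derivative $O(1+h|f''|)$. We use it to identify normal vectors to $\gamma$ with complex numbers. Since the Jacobi operator is the linearization of the acceleration,
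\begin{equation}\label{accel}
\nabla_s\gamma'=k+O(h^2(1+|f''|)),\qquad k:=h(D^2f+\mathcal Rf).
\end{equation}
By \eqref{fbounds} the curvature of $\gamma$ is $o(\ep^{-1/2})$. So $(\xi,s)\mapsto\exp_{\gamma(s)}\xi$ parametrizes the tube $\{r\le2\ep^{1/2}\}$, with $r=|\xi|$.

\subsection{The Biot-Savart field}
Let $\mathcal G$ be the kernel of $2\pi\curl$ composed with the Green operator of the Hodge Laplacian on vector fields. In $\R^3$ it is $\mathcal G(p,q)a=\frac12a\times(p-q)/|p-q|^3$. On a closed manifold, the Green kernel is parallel transport divided by $4\pi\dist(p,q)$, plus a remainder with bounded gradient. This is Hadamard's parametrix, see \cite{dR}. Hence, in normal coordinates about any point,
\begin{equation}\label{kernel}
\mathcal G(p,q)a=\frac12\,\frac{a\times(p-q)}{|p-q|^3}+O\Big(|a|\frac{|p|^2+|q|^2}{|p-q|^2}\Big).
\end{equation}
Define
\[
B(p):=\int d(s)\,\mathcal G(p,\gamma(s))\gamma'(s)\,ds+B_1(p).
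\]
In case (ii) we integrate over the lifted curves in $\R^3$ and take $B_1=0$. In case (i) we fix loops away from $\Lambda$ that form a basis of $H_1(M;\Z)$ modulo torsion. We let $B_1$ be the harmonic field for which $B$ has zero circulation on these loops. It is bounded and depends continuously on $f$.

Off $\Gamma$ the field $B$ has no curl and no divergence, and its circulation around $\gamma(s)$ is $2\pi d(s)$. All its periods lie in $2\pi\Z$. In $\R^3$ this holds because meridians generate the homology of the complement of the curves. In case (i), the homological assumption provides a circle-valued map on $M\setminus\Gamma$ with the same circulations around $\Gamma$. So some harmonic correction makes all periods lie in $2\pi\Z$, and it differs from $B_1$ by a field with periods in $2\pi\Z$.

Thus $B=\nabla\theta$ for a well-defined map $e^{i\theta}$. In case (ii), an integration by parts along the curves gives
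\begin{equation}\label{Binfty}
B=\bar d\,\frac{ix}{|x|^2}+O(|x|^{-2})\qquad\text{as }|x|\to\infty,
\end{equation}
and so $e^{i\theta}$ has the equivariance required in Section \ref{S.def}.

Fix a small $t_0>0$ and define
\[
\mathcal Mk(s):=\frac12\int_{\ep<|t|<t_0}k(s+t)\frac{dt}{|t|}.
\]
This is a Fourier multiplier with symbol
\begin{equation}\label{symbol}
\widehat{\mathcal M}(\mu)=\int_\ep^{t_0}\frac{\cos\mu t}t\,dt=\big(L-\log(1+|\mu|)\big)_++O(1).
\end{equation}
Let $\F_\ep(f)$ be given by \eqref{F.def} with $D^2f+\mathcal Rf$ replaced by $h^2\mathcal M(D^2f+\mathcal Rf)$.

\begin{lemma}\label{L.B}
$(a)$ We have $|\nabla^jB|\le Cr^{-1-j}$ for $j\le2$.

$(b)$ In a fixed neighborhood of $\Lambda$,
\[
B(x,z)=\sum_{z(s)=z}d(s)\frac{i(x-hf(s))}{|x-hf(s)|^2}+O(1+h/r).
\]

$(c)$ At $\exp_{\gamma(s)}\xi$ with $r=|\xi|\le2\ep^{1/2}$,
\[
B=d(s)\Big(\frac{i\xi}{r^2}+\frac i{2h}\F_\ep(f)(s)\Big)+E,\qquad
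\Big\|\sup_{|\xi|=r}|E|\Big\|_{L^2(\Sigma)}\le C\Big(1+\Big|\log\frac r\ep\Big|\Big).
\]
Moreover $|B-d(s)i\xi/r^2|\lesssim K^{1/2}(1+|\log(r/\ep)|)$.
\end{lemma}

\begin{proof}
{\bf Step 1.} The bound $|B|\le C/r$ follows from $|\mathcal G|\le C\dist^{-2}$. Interior estimates for harmonic fields then give $(a)$.

For $(b)$, use normal coordinates at $z\in\Lambda$. For $|t|<t_0$, the strand through $s$ is a curve $c(t)=(hf(s),t)+O(h|t|)$ with $c'=e_3+O(h)$. Put $\varrho=|x-hf(s)|$. By \eqref{kernel}, its integrand differs from that of the vertical line through $(hf(s),0)$ by $O(1+h(\varrho+|t|)^{-2})$. So this strand contributes the corresponding term of the sum, up to $O(1+h/\varrho)$. The rest of $\Gamma$ contributes $O(1)$.

In the situation of $(c)$, the strands through $s'\sim s$ have $\varrho\ge ch$. Together they contribute
\[
h^{-1}\sum_{s'\sim s} d(s')\frac{i(f(s)-f(s'))}{|f(s)-f(s')|^2}+O(1).
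\]

{\bf Step 2.} It remains to treat the strand through $s$ itself, and we may take $d(s)=1$. In normal coordinates at $\gamma(s)$ write $\gamma(s+t)=v(s)te_3+a(t)$, so that $a(0)=a'(0)=0$. The Christoffel symbols are $O(|t|)$, and our frame turns by $O(h+|t|)$ between $s$ and $s+t$. Hence \eqref{accel} gives
\begin{equation}\label{a''}
a''(t)=k(s+t)+O\big((|t|+h^2)(1+|f''(s+t)|)\big).
\end{equation}
Writing $\|\cdot\|$ for the norm of $L^2(ds)$, we deduce
\[
|a'|+|a|/|t|\le C(h+|t|),\qquad\|a'\|+\|a\|/|t|\le C|t|(h+|t|).
\]
Let $y=\xi-vte_3$, so that $|y|$ and $|y-a|$ are comparable to $r+|t|$. Up to $O(1)$, twice the integrand defining $B$ is
\begin{multline*}
\frac{(ve_3+a')\times(y-a)}{|y-a|^3}=\frac{ve_3\times\xi}{|y|^3}+\frac{ve_3\times(ta'-a)}{|y|^3}\\
+O\Big(\Big(|a'|+\frac{|a|}{|t|}\Big)\Big(\frac r{|y|^3}+\frac{h+|t|}{|y|^2}\Big)\Big).
\end{multline*}
We integrate over $|t|<t_0$, using Minkowski's inequality for the errors. The first term gives $2i\xi/r^2+O(1)$. The remainder has norm at most $C(1+h^2|\log r|)$, and this is at most $C(1+|\log(r/\ep)|)$.

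In the second term we have $ta'-a=\int_0^tt'a''(t')dt'$. With errors of the same size, we may replace $v|y|^{-3}$ by $|t|^{-3}{\bf 1}_{|t|>r}$, and, by \eqref{a''}, $a''(t')$ by $k(s+t')$. Fubini's theorem turns the result into
\[
\frac i2\int_{r<|t|<t_0}k(s+t)\frac{dt}{|t|}
\]
up to an error of norm $Ch$. Changing the lower limit from $r$ to $\ep$ costs $Ch|\log(r/\ep)|$. So the strand contributes $i\xi/r^2+\frac i2\mathcal Mk$, up to an admissible error. With Step 1 this proves the formula in $(c)$. The last bound follows from the same computation, with the $L^\infty$ bound on $f''$ in place of the $L^2$ bound.
\end{proof}

\section{The approximate solution}\label{S.ansatz}

From here to the end of Section \ref{S.exist} we divide all lengths by $\ep$. The equation becomes
\[
S(u):=\Delta u+(1-|u|^2)u=0,
\]
on a manifold whose geometry is bounded uniformly in $\ep$. We keep the names $r,\xi,B$ for the rescaled quantities. Functions on $\Sigma$ are regarded as functions of $\sigma=s/\ep$, and for them $\|\cdot\|$ now denotes the norm of $L^2(d\sigma)$. Then $P$ keeps the frequencies up to $\ep^\delta$. We continue to write $f''$ for the derivative in $s$, and we set
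\[
\nu:=\ep^{1/2},\qquad\kappa:=\ep^{2\delta},\qquad R:=\ep^{-3\delta}.
\]

In the tube $\{r\le2/\nu\}$, the metric in the coordinates $(\xi,\sigma)$ satisfies
\begin{equation}\label{metric}
g=d\xi^2+v^2d\sigma^2+O(\nu^{1+\delta}r),\qquad\Delta r=\frac1r+O(\ep(1+|f''|)),\qquad|\nabla^2r|\le\frac Cr .
\end{equation}
Let $e_r,e_\vartheta$ be the polar unit vectors in the normal discs. Lemma \ref{L.B}$(c)$ now reads $B=d\,e_\vartheta/r+b$, where $b=b_0(\sigma)+E$ and
\begin{equation}\label{b}
\begin{gathered}
b_0=\frac{id\ep}{2h}\F_\ep(f),\qquad\|b_0\|\le\frac{C\nu}h,\\
\Big\|\sup_{|\xi|=r}|E|\Big\|\le C\nu(1+|\log r|),\qquad|b|\lesssim\nu(1+|\log r|).
\end{gathered}
\end{equation}
Our approximate solution is
\[
U:=\rho e^{i\theta},\qquad\rho:=\chi(\nu r)w(r)+(1-\chi(\nu r))\big(1-\tfrac12|B|^2\big).
\]
For $r\le1/\nu$ we can write
\begin{equation}\label{psi}
U=e^{i\psi}W(\xi),\qquad e^{i\psi}:=e^{i(\theta-d\vartheta)},\qquad|\nabla\psi|\lesssim\nu(1+|\log r|).
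\end{equation}
In particular $U$ is Lipschitz. Since $\dv B=0$,
\[
S(U)=e^{i\theta}(S_1+iS_2),\qquad S_1=\Delta\rho+(1-\rho^2-|B|^2)\rho,\qquad S_2=2\nabla\rho\cdot B .
\]
This holds across $\Gamma$ in the sense of distributions, because a curve has zero capacity.

For $\tau\in L^2(\Sigma;\C)$, define the translation field $\mathcal T\tau$ and the force $F\in L^2(\Sigma;\C)$ by
\[
\mathcal T\tau:=\chi(r/R)e^{i\psi}\,\tau(\sigma)\cdot\nabla W(\xi),\qquad\int F\cdot\tau\,d\sigma:=\int_M\la S(U),\mathcal T\tau\ra .
\]
We also use the weight $m:=(1+r)^{-1}(1+\ep r)^{-1}$.

\begin{lemma}\label{L.error}
We have $\|S_1\|_{L^2}+\|S_2/m\|_{L^2}\lesssim\nu$, and $|S(U)|\lesssim\nu(1+|\log r|)$ for $r\le R_1$. Moreover,
\begin{equation}\label{force}
\Big\|F+\frac{\pi\ep}h\F_\ep(f)\Big\|\le C\nu .
\end{equation}
\end{lemma}

\begin{proof}
For $r\le1/\nu$, the equation for $w$ and \eqref{metric} give
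\begin{equation}\label{S12}
S_1=-\frac{2dw}re_\vartheta\cdot b-w|b|^2+O(\ep(1+|f''|)w'),\qquad S_2=2w'e_r\cdot b .
\end{equation}
This yields the pointwise bound. As $|b|\le C/r$, we also have
\[
|S_1|+|S_2|/m\lesssim\frac{|b|+\ep(1+|f''|)}{1+r}.
\]
By \eqref{b} and \eqref{fbounds}, the right side has norm $\lesssim\nu$ in $L^2(\{r\le2/\nu\})$.

For $r\ge1/\nu$, Lemma \ref{L.B}$(a)$ shows that $S_1$ and $S_2$ are $O(r^{-4})$, except for an additional term $O(|b|/r)$ in $S_1$ where $r\le2/\nu$. The set $\{r\le t\}$ has volume at most $Ct^2/\ep$. So $\int_{r\ge1/\nu}r^{-8}m^{-2}\le C\nu^4/\ep=C\nu^2$, and the first assertion follows.

Next,
\[
\la S(U),\mathcal T\tau\ra=\chi(r/R)\Big(S_1w'\,\tau\cdot e_r+S_2\frac{dw}r\,\tau\cdot e_\vartheta\Big).
\]
In \eqref{S12}, the terms linear in $b_0$ contribute $2d\,\chi(r/R)\,r^{-1}ww'\,(ib_0)\cdot\tau$. Over a normal disc this integrates to $2\pi d\,(ib_0)\cdot\tau\,(1+O(R^{-2}))$, and $2\pi d\,ib_0=-\pi\ep h^{-1}\F_\ep(f)$. The terms containing $E$, $|b|^2$ or $\ep(1+|f''|)$ carry a factor $O((1+r)^{-3})$, so they contribute at most $C\nu$ to $F$ in $L^2$. Finally, the volume element is $(1+O(h^2+\nu r))d\xi\,d\sigma$, which changes $F$ by $O(h\nu)$.
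\end{proof}

\begin{lemma}\label{L.hardy}
If $\beta$ is a real function on $M$ with $\nabla\beta\in L^2$, there is a constant $\bar\beta$ such that $\|m(\beta-\bar\beta)\|_{L^2}\lesssim\|\nabla\beta\|_{L^2}$. If $\beta=0$ on $\{r\le1\}$, one may take $\bar\beta=0$.
\end{lemma}

\begin{proof}
Let $\bar\beta$ be the mean of $\beta$ over $M_0$, where $M_0=M$ in case (i) and $M_0=\{|x|\le2/\ep\}$ in case (ii). Poincar\'e's inequality gives $\ep\|\beta-\bar\beta\|_{L^2(M_0)}\le C\|\nabla\beta\|_{L^2}$. This suffices in the part of $M_0$ at distance at least $t_0/\ep$ from $\Lambda$. In case (ii), Hardy's inequality along the rays in $x$ extends the bound to $M\setminus M_0$.

Near $\Lambda$, let $\beta_z$ be the mean of $\beta$ over the normal disc $D_z$ of radius $t_0/\ep$. The planar Hardy inequality, applied about each of the points of $\Gamma\cap D_z$, gives
\[
\int_{D_z}m^2|\beta-\beta_z|^2\le CL^2\int_{D_z}|\nabla\beta|^2 .
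\]
Also $\int_{D_z}m^2\le CL$, and
\[
\int|\beta_z-\bar\beta|^2dz\le C\ep^2\|\beta-\bar\beta\|_{L^2(M_0)}^2\le C\|\nabla\beta\|_{L^2}^2 .
\]
This proves the first claim. If $\beta=0$ on $\{r\le1\}$, it gives $\bar\beta^2/\ep\lesssim\|\nabla\beta\|^2_{L^2}$. The second claim follows because $\int m^2\lesssim1/\ep$.
\end{proof}

Let $X$ be the Hilbert space of maps $\Phi\in H^1_{loc}(M)$ for which $\|\Phi\|_X^2:=\int_M\mathsf n(\Phi)$ is finite. Since $\la S(U),\Phi\ra=\la S(U),\vp\ra+\rho S_2\beta$, the last two lemmas give
\begin{equation}\label{Sdual}
\int_M|\la S(U),\Phi\ra|\lesssim\nu\|\Phi\|_X .
\end{equation}

\section{Linear estimates}\label{S.linear}

For $\Phi\in X$, write $\hat\Phi=e^{-i\psi}\Phi$ in the tube. Let $\tau_0(\Phi)$ and $\tau(\Phi)$ be the functions of $\sigma$ obtained by applying the definitions of Section \ref{S.prelim} to $\hat\Phi(\cdot,\sigma)$. Set
\[
\Phi^\flat:=\Phi-\mathcal T\tau(\Phi).
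\]
Fix a smooth function $\zeta\ge0$ of $s\in\Sigma$, not identically zero, and define the penalized form
\[
\Q(\Phi):=\int_Mq_U(\Phi)+\kappa^2\|P\tau(\Phi)\|^2+\ep\Big(\int\zeta\,\tau_0(\Phi)\,d\sigma\Big)^2 .
\]

\begin{proposition}\label{P.coercive}
For small $\ep$ and all $\Phi\in X$,
\[
\|\Phi^\flat\|_X^2+\|\p_\sigma\tau(\Phi)\|^2+\kappa^2\|\Phi\|_X^2+\kappa^2\|P\tau(\Phi)\|^2\lesssim\Q(\Phi).
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} In $\{r\le2R\}$ we use \eqref{metric} and \eqref{psi} to replace the metric by $d\xi^2+v^2d\sigma^2$, and $(U,\Phi)$ by $(W,\hat\Phi)$. The density $q_U(\Phi)$ becomes $q_W(\hat\Phi)+v^{-2}|\p_\sigma\hat\Phi|^2$, where $q_W$ involves only $\xi$-derivatives. The total error is $\lesssim\nu R\|\Phi\|_X^2$. Here the logarithm in \eqref{psi} is harmless, since $\int_{r<1}|\log r|^2|\vp|^2\le C\|\vp\|^2_{H^1}$. Let
\[
A:=\int_{r\ge2R}\mathsf n(\Phi)+\iint_{|\xi|<2R}\big(\mathsf n(\hat\Phi^\perp)+|\p_\sigma\hat\Phi|^2\big)d\xi\,d\sigma,
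\]
where $\mathsf n(\hat\Phi^\perp)$ also involves only $\xi$-derivatives. By \eqref{outer} and Lemma \ref{L.2d},
\begin{equation}\label{step1}
\int q_U(\Phi)\ge cA-CR^{-2}\|\tau\|^2-\ep^{1/3}\|\Phi\|_X^2 .
\end{equation}
Let $A_1$ be the sum of $A$ and the two penalty terms of $\Q$. Clearly $\|\p_\sigma\tau\|^2+\|\p_\sigma\tau_0\|^2\le CA$. Since
\begin{equation}\label{high}
\|(1-P)\tau\|\le\ep^{-\delta}\|\p_\sigma\tau\|,
\end{equation}
we also have $\kappa^2\|\tau\|^2\le CA_1$.

{\bf Step 2.} In $\{r\le2R\}$,
\[
e^{-i\psi}\Phi^\flat=\tau_0\,iW+\Xi,\qquad\Xi:=\hat\Phi^\perp+(1-\chi(r/R))\tau\cdot\nabla W .
\]
The planar energy $\iint\mathsf n(\Xi)$ is at most $CA+CR^{-2}\|\tau\|^2\le CA_1$. The $\sigma$-derivative of $e^{-i\psi}\Phi^\flat$ is $\p_\sigma\hat\Phi-\chi(r/R)\p_\sigma\tau\cdot\nabla W$, whose squared $L^2$ norm is at most $CLA$. It bounds pointwise the $\sigma$-derivatives of both components in \eqref{split}. Hence
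\begin{equation}\label{flat}
\|\Phi^\flat\|_X^2\lesssim A_1+\|\tau_0\|^2 .
\end{equation}

To estimate $\tau_0$, consider the function $\beta^\sharp:=\beta(\Phi^\flat)+\chi(r/R_1)\tau_0$ on $M$. In $\{r\le2R\}$ it equals $\tau_0+\beta(\Xi)$, so the preceding bounds give $\|\nabla\beta^\sharp\|^2_{L^2}\lesssim A_1$. As $\beta^\sharp=\tau_0$ for $r\le1$, Lemma \ref{L.hardy} provides a constant $\bar\beta$ with $\|\tau_0-\bar\beta\|^2\lesssim A_1$. Now $\int\zeta\,d\sigma\ge c/\ep$ and $\|\zeta\|^2\le C/\ep$, so
\[
\bar\beta^2/\ep\le C\ep\Big(\int\zeta\tau_0\,d\sigma\Big)^2+C\|\tau_0-\bar\beta\|^2\lesssim A_1 .
\]
Thus $\|\tau_0\|^2\lesssim A_1$, and \eqref{flat} gives $\|\Phi^\flat\|_X^2\lesssim A_1$.

{\bf Step 3.} Since $\|\mathcal T\tau\|_X\lesssim\|\tau\|+\|\p_\sigma\tau\|$, we obtain $\kappa^2\|\Phi\|_X^2\lesssim A_1$. Both $R^{-2}$ and $\ep^{1/3}$ are smaller than $\kappa^2$ by a power of $\ep$. The negative terms in \eqref{step1} are therefore $o(A_1)$, and $\Q(\Phi)\ge cA_1$.
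\end{proof}

For the nonlinear terms we need one more derivative. Let
\[
\|\Phi\|_*:=\|\nabla\beta\|_{H^1}+\|\vp\|_{H^2}.
\]
We say that a linear functional $\mathcal E$ on $X$ has \emph{size} at most $a$ if $|\mathcal E[\Psi]|\le a\|\Psi\|_X$ and $|\mathcal E[\Psi]|\le a\|\Psi\|_{L^2}$ for all compactly supported $\Psi$.

\begin{lemma}\label{L.reg}
If $\Phi\in X$ and $\Q(\Phi,\cdot)$ has size at most $a$, then $\|\Phi\|_*\le C(\|\Phi\|_X+a)$.
\end{lemma}

\begin{proof}
The penalty terms have size at most $C\|\Phi\|_X$. Let $(\tilde\beta,\tilde\vp)$ be the components of $\Psi$. They satisfy $|\tilde\beta|+|\tilde\vp|\le C|\Psi|$. On $\{r\ge R_1\}$, which contains the supports of $\beta$ and $\tilde\beta$, the map $U$ is bounded in $C^2$. Integrating by parts in $\int q_U(\Phi,\Psi)$, we find that
\[
\|\Delta\vp+iU\Delta\beta\|_{L^2}\le C(\|\Phi\|_X+a).
\]
Where $r>2R_1$ we have $\vp=\eta e^{i\theta}$, so this controls $\Delta\eta$ and $\Delta\beta$ separately. Where $r<4R_1$ it controls $\Delta\Phi$, and there $\|\Phi\|_{H^1}\le C\|\Phi\|_X$. Now apply interior $H^2$ estimates on balls of fixed radius, subtracting from $\beta$ its mean on each ball, and sum.
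\end{proof}

\section{The gluing construction}\label{S.glue}

Let $\J:H^2(\Sigma)\to L^2(\Sigma)$ be the linearization of $\F$ at $f_*$. It is self-adjoint and Fredholm. In the next statement the norms of $f$ and $y$ refer to the original variable $s$.

\begin{proposition}\label{P.glue}
Let $\Y$ be a finite-dimensional space of smooth functions with $L^2(\Sigma)=\Ran\J\oplus\Y$. For small $\ep$ there are $f\in\A$, $y\in\F(f_*)+\Y$, $\lambda\in\R$ and $\Phi\in X$ with
\[
\|f-f_*\|_{H^2}+\|y-\F(f_*)\|_{L^2}\le Ch,\qquad\|\Phi\|_*+|\lambda|\le\ep^{1/3},
\]
such that $u:=e^{i\beta}(U+\vp)$ satisfies
\begin{equation}\label{forced}
\int_M\la S(u),\Psi\ra=\int\big(Y\cdot\tau(\Psi)+\lambda\zeta\tau_0(\Psi)\big)d\sigma,\qquad Y:=-\frac{\pi\ep}hy,
\end{equation}
for all compactly supported $\Psi\in L^2$. In the original scale, the maps $u$ realize $f_*$.
\end{proposition}

In particular $S(u)$ is supported in the part of the tube $\{r\le1\}$ that lies over the supports of $y$ and $\zeta$.

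\begin{proof}
{\bf Step 1.} (\emph{Expansion.}) Let $V=U+\vp$ and $u=e^{i\beta}V$. Let $\Psi$ be compactly supported, with components $(\tilde\beta,\tilde\vp)$. Differentiating the energy of $u$ in the direction $\Psi$ gives
\begin{align}
-\int\la S(u),e^{i\beta}(\Psi+i\tilde\beta\vp)\ra
&=\int\la\nabla V+iV\nabla\beta,\nabla\tilde\vp+i\tilde\vp\nabla\beta+iV\nabla\tilde\beta\ra-(1-|V|^2)\la V,\tilde\vp\ra\nonumber\\
&=-\int\la S(U),\Psi\ra+\int q_U(\Phi,\Psi)+\mathcal N(\Phi)[\Psi].\label{expand}
\end{align}
Here $\mathcal N(\Phi)[\Psi]=\int\la N_1,\tilde\vp\ra+N_2\cdot\nabla\tilde\beta$, where
\begin{align*}
N_1&=-\dv(i\vp\nabla\beta)-i(\nabla\vp+iV\nabla\beta)\cdot\nabla\beta+|\vp|^2U+(2\la U,\vp\ra+|\vp|^2)\vp,\\
N_2&=\la U,\vp\ra\nabla\beta+\la\nabla\vp+iV\nabla\beta,i\vp\ra .
\end{align*}
The embeddings $H^2\subset L^\infty$ and $H^1\subset L^4$ bound $N_1$ in $L^2$ and $N_2$ in $H^1$. On the unit ball of $\|\cdot\|_*$, they show that $\mathcal N(\Phi_1)-\mathcal N(\Phi_2)$ has size at most $C(\|\Phi_1\|_*+\|\Phi_2\|_*)\|\Phi_1-\Phi_2\|_*$.

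{\bf Step 2.} (\emph{The penalized problem.}) Fix $f\in\A$ and $y\in\F(f_*)+\Y$ with $\|y-\F(f_*)\|_{L^2}\le1$. We solve
\begin{equation}\label{penal}
\Q(\Phi,\Psi)=\mathcal E[\Psi]-\mathcal N(\Phi)[\Psi]\qquad\text{for all }\Psi\in X,
\end{equation}
where
\[
\mathcal E[\Psi]:=\int\la S(U),\Psi\ra-\int\big(Y+P(F-Y)\big)\cdot\tau(\Psi)\,d\sigma .
\]
By Lemma \ref{L.error} and \eqref{Sdual}, we have $\|F\|+\|Y\|\lesssim\nu$, and $\mathcal E$ has size $\lesssim\nu$. The key point is that, by the definition of $F$,
\[
\mathcal E[\Psi]=\int\la S(U),\Psi^\flat\ra+\int(F-Y)\cdot(1-P)\tau(\Psi)\,d\sigma .
\]
So \eqref{Sdual}, \eqref{high} and Proposition \ref{P.coercive} give a bound in which $\kappa$ does not appear:
\[
|\mathcal E[\Psi]|\lesssim\nu\ep^{-\delta}\Q(\Psi)^{1/2}.
\]

Given $\Phi$ with $\|\Phi\|_*\le\nu\ep^{-4\delta}$, let $\bar\Phi\in X$ solve $\Q(\bar\Phi,\cdot)=\mathcal E-\mathcal N(\Phi)$. It exists by the Lax-Milgram lemma. Testing with $\bar\Phi$ and using Lemma \ref{L.reg}, we get
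\[
\Q(\bar\Phi)^{1/2}\lesssim\nu\ep^{-\delta}+\kappa^{-1}\|\Phi\|_*^2\lesssim\nu\ep^{-\delta},\qquad\|\bar\Phi\|_*\lesssim\nu\ep^{-3\delta}.
\]
In the same way, $\Phi\mapsto\bar\Phi$ has Lipschitz constant $\lesssim\kappa^{-2}\nu\ep^{-4\delta}=\ep^{1/2-8\delta}$. So \eqref{penal} has a unique solution in this ball. It satisfies
\begin{equation}\label{penalsmall}
\|\kappa^2P\tau(\Phi)\|\lesssim\kappa\,\Q(\Phi)^{1/2}\lesssim\nu\ep^{\delta}.
\end{equation}
Put $\lambda:=\ep\int\zeta\tau_0(\Phi)d\sigma$. Then $|\lambda|\le C\nu\|\Phi\|_X$, so $\|\Phi\|_*+|\lambda|\le\ep^{1/3}$.

The map $\Psi\mapsto e^{i\beta}(\Psi+i\tilde\beta\vp)$ is pointwise invertible, and it is the identity for $r\le R_1$. Comparing \eqref{expand} with \eqref{penal}, we see that \eqref{forced} holds with $Y$ replaced by
\[
Y+P\big(F-Y+\kappa^2\tau(\Phi)\big).
\]

The functions $PF$ and $P\tau(\Phi)$ depend continuously on the finite-dimensional parameter $(f,y)$. Indeed, fix $\ep$ and let the parameters converge. After normalizing the constant in $\theta$, the maps $U$ converge in $H^2_{loc}$. Any weak limit of the pairs $(\beta,\vp)$ lies in the same ball and solves the limiting equation \eqref{penal}, so it is the unique solution.

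{\bf Step 3.} (\emph{The reduced problem.}) It remains to choose $(f,y)$ so that $P(F-Y+\kappa^2\tau(\Phi))=0$. In this step we return to the variable $s$. By \eqref{force} and \eqref{penalsmall}, the condition reads
\begin{equation}\label{reduced}
P\big(\F_\ep(f)-y+e(f,y)\big)=0,\qquad\|e(f,y)\|_{L^2(\Sigma)}\le Ch,
\end{equation}
with $e$ continuous.

By \eqref{symbol}, the operators $h^2\mathcal M$ are uniformly bounded on $L^2$ and converge strongly to the identity. On $\Ran P$ they are bounded below by $\delta/2$. Since $f_*$ is smooth, we also have $\|\F_\ep(f_*)-\F(f_*)\|_{L^2}\le Ch^2$. Let $\J_\ep$ be the linearization of $\F_\ep$ at $f_*$, and consider
\[
(\Ran P\cap(\ker\J)^\perp)\times\Y\longrightarrow\Ran P,\qquad(g,y_1)\longmapsto P(\J_\ep g-y_1).
\]
For small $\ep$ the two spaces have the same dimension. We claim that
\[
\|g\|_{H^2}+\|y_1\|_{L^2}\le C\|P(\J_\ep g-y_1)\|_{L^2}.
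\]
Otherwise there is a sequence for which the left side is $1$ and the norm on the right tends to $0$. The lower bound on $h^2\mathcal M$ gives $1\le C(\|g\|_{H^1}+\|y_1\|_{L^2})+o(1)$. So a subsequence has a nonzero weak limit, which satisfies $\J g=y_1$ and $g\perp\ker\J$. This is impossible, because $\Ran\J\cap\Y=\{0\}$.

Now write $f=Pf_*+g$ and $y=\F(f_*)+y_1$. Equation \eqref{reduced} says that $P(\J_\ep g-y_1)$ equals a continuous function of $(g,y_1)$ whose norm is at most $C(h+\|g\|_{H^2}^2)$. Brouwer's theorem gives a solution with $\|g\|_{H^2}+\|y_1\|_{L^2}\le Ch$. This proves \eqref{forced}.

{\bf Step 4.} (\emph{Zeros and energy.}) We have $|u|=\rho+O(\ep^{1/3})$ everywhere, so $u\neq0$ for $r\ge1$. For $r\le R_1$ we have $u=U+\vp$ and $\Delta\vp=S(u)-S(U)+O(|\vp|)$. By \eqref{forced} and Lemma \ref{L.error}, the right side is $O(\ep^{1/3})$ in $L^4$ of each unit ball. Hence $\|\vp\|_{C^1(r\le1)}\le C\ep^{1/3}$.

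By \eqref{psi}, on each normal disc $\{|\xi|\le1\}$ the map $u$ is then within $C\ep^{1/3}$, in $C^1$, of $e^{i\psi(0,\sigma)}W$. Also $|\p_\sigma u|\le C\ep^{1/3}$. As $W$ is a diffeomorphism onto its image, $u$ has exactly one zero $\xi(\sigma)$ in each disc. This zero is nondegenerate and has degree $d$, and $|\xi|+|\p_\sigma\xi|\le C\ep^{1/3}$. Since $\|f-f_*\|_{C^1}\le Ch$, we obtain (R1) and (R2).

Finally, $\nabla u=e^{i\beta}(\nabla U+\nabla\vp+iV\nabla\beta)$, so $u$ and $U$ have the same energy to leading order. In the original scale, $e_\ep(U)$ differs from $\frac12|B|^2{\bf 1}_{r>\ep}$ by a term with bounded integral. Then (R3) follows from parts $(a)$ and $(b)$ of Lemma \ref{L.B}.
\end{proof}

\section{The proofs of the existence results}\label{S.exist}

In all three proofs, once $S(u)=0$ in a region, $u$ and its zero set are smooth there.

\begin{proof}[Proof of Theorem \ref{T.closed}]
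Apply Proposition \ref{P.glue} with $f_*$ the given solution, $\Y=\{0\}$ and $\zeta=1$. Then $y=0$. Since $\la S(u),iu\ra=\dv\la\nabla u,iu\ra$, testing \eqref{forced} with $iu$ gives $\lambda\int\tau_0(iu)d\sigma=0$. But $\tau_0(iu)=1+O(\ep^{1/3})$, so $\lambda=0$ and $S(u)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.entire}]
We are in case (ii). Apply Proposition \ref{P.glue} with $f_*$ the given orbit, $\Y=\ker\J$ and $\zeta=1$. We must show that $y$ and $\lambda$ vanish, and for this we use the conservation laws attached to the symmetries.

By nondegeneracy,
\[
y=c_0+c_1if_*-c_2Df_*,\qquad|c_0|+|c_1|+|c_2|\le C\|y\|_{L^2(ds)},
\]
where $c_0=0$ unless $e^{i\alpha}=1$. Let $Z$ be the Killing field of $M$ whose components, in terms of the original coordinates, are $(c_0+c_1ix/h,\;c_2/h)$.

{\bf Step 1.} We claim that
\begin{equation}\label{noether}
\int\la S(u),iu\ra=0,\qquad\int\la S(u),Z\cdot\nabla u\ra=0 .
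\end{equation}
The integrands are compactly supported. Up to sign they are the divergences of $\la\nabla u,iu\ra$ and of $e_1(u)Z-\la Z\cdot\nabla u,\nabla u\ra$.

Multiply by $\chi(|x|/\varrho)$ and let $\varrho\to\infty$ with $\ep$ fixed. By \eqref{Binfty} and $\|\Phi\|_X<\infty$, the energy of $u$ in $\{\varrho<|x|<2\varrho\}$ stays bounded, and the $L^2$ norm of $\p_{|x|}u$ there tends to $0$. The rotational and vertical parts of $Z$ are tangent to the cylinders $\{|x|=\text{const}\}$ and grow at most linearly, and the remaining part is constant. So all the terms containing the gradient of the cutoff tend to $0$. This proves \eqref{noether}.

{\bf Step 2.} Put $|y|:=\|y\|_{L^2(ds)}$, so that $\|Y\|=\pi\nu|y|/h$. We have $\tau(iU)=0$, hence $\|\tau(iu)\|\le C\ep^{1/3}$. The first identity in \eqref{noether} and \eqref{forced} then give
\[
|\lambda|\le C\ep^{4/3}\|Y\| .
\]
Near $\Gamma$ we have $|Z|\le C|y|/h$. The normal component of $Z$ along $\gamma$ is
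\[
c_0+c_1if-c_2Df+O(h|y|)=y+O(h|y|).
\]
By \eqref{metric}, \eqref{psi} and the $C^1$ bound on $\vp$, it follows that $\tau(Z\cdot\nabla u)=y+O(h|y|)$ and $|\tau_0(Z\cdot\nabla u)|\le C|y|/h$. The second identity in \eqref{noether} becomes
\[
0=-\frac\pi h|y|^2(1+O(h))+O\Big(\frac{|\lambda||y|}{\ep h}\Big)=-\frac\pi h|y|^2(1+o(1)).
\]
Hence $y=0$, and then $\lambda=0$. So $u$ solves the equation and realizes $f_*$. Finally $|u|\to1$ as $|x|\to\infty$, because $\vp\in H^2$.
\end{proof}

\begin{proof}[Proof of existence in Theorem \ref{T.local}]
Let $f$ solve \eqref{nbody}, and let $I'\subset I$ be a compact interval. The space of $n$ distinct labelled points in $\C$ is connected. So there is a smooth, collision-free, periodic $f_*$ that agrees with $f$ near $I'$ and has period $\ell>|I'|$. We are in case (ii) with $\alpha=0$, and $\F(f_*)$ vanishes near $I'$.

Choose $\zeta=\zeta(z)\geq0$, nonzero and supported away from $I'$, and let $\Y=\zeta\ker\J$. Suppose that $g\in\ker\J$ and $\zeta g\in\Ran\J$. Then $\int\zeta|g|^2=0$, so $g$ vanishes on an interval, and $g=0$ by uniqueness for ordinary differential equations. Thus $\Y$ is a complement of $\Ran\J$.

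In Proposition \ref{P.glue} both $y$ and $\zeta$ now vanish on a fixed neighborhood of $I'$. So $u$ solves \eqref{GL} in $\C\times I'$. Properties (R1)--(R3) give (C1), (C2) and the description of the zero set. Letting $I'$ increase to $I$ slowly as $\ep\to0$ completes the proof.
\end{proof}

\section{The proof of necessity in Theorem \ref{T.local}}\label{S.conv}

We return to the original scale, and we write $j(u)=\la\nabla u,iu\ra$ and $Ju=\frac12\curl j(u)$. A solution of \eqref{GL} has $\dv j(u)=0$, and its stress-energy tensor
\[
\mathsf T_{ab}=e_\ep(u)\delta_{ab}-\la\p_au,\p_bu\ra
\]
is divergence free. We use three known facts.
\begin{enumerate}
\item[(F1)] For a solution, $\varrho^{-1}\int_{B_\varrho(p)}e_\ep(u)$ is nondecreasing in $\varrho$ \cite{BBO}.
\item[(F2)] If $\int_Oe_\ep(u_\ep)\le C|\log\ep|$ on a ball $O\subset\R^3$, then $Ju_\ep$ is bounded and precompact in the dual of $C^{0,1}_c(O)$. Every limit is $\pi$ times an integer multiplicity $1$-current without boundary \cite{JSo,abo}.
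\item[(F3)] Suppose that a map on a planar disc of radius $\varrho$ has modulus at least $\frac12$, and nonzero degree, outside the concentric disc of radius $\varrho/2$. Then its energy is at least $\pi\log(\varrho/\ep)-C$ \cite{Jl,Sa}.
\end{enumerate}
Assume that $(u_\ep)$ clusters along $f$.

\medskip
{\bf Step 1.} (\emph{Each filament has tension $\pi L$.}) By (C1) and (F3), on each horizontal slice and for each small $\varrho$, the disc of radius $\varrho h$ about $hf_k(z)$ carries energy at least $\pi L-o(L)$. This is locally uniform in $z$, and it counts only $x$-derivatives. By (C2) these $n$ discs account for all of the energy to leading order. So $\int|\p_zu_\ep|^2=o(L)$ on compact sets, and
\begin{equation}\label{tension}
\frac1L\int\Theta(x/h,z)\,\mathsf T_{zz}\,dx\,dz\to\pi\sum_k\int\Theta(f_k(z),z)\,dz\qquad\text{for }\Theta\in C_c(\C\times I).
\end{equation}
Since the normalized energy concentrates on a null set, the Cauchy-Schwarz inequality also gives, on compact sets,
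\begin{equation}\label{jL1}
\|j(u_\ep)\|_{L^1}=o(1/h).
\end{equation}

\medskip
{\bf Step 2.} (\emph{The current at scale $h$.}) Let $z_\ep\to z_0\in I$, and set $\tilde u(p)=u_\ep((0,z_\ep)+hp)$. This solves \eqref{GL} with parameter $\tilde\ep=\ep/h$. By (F1), its energy in $B_\varrho$ is at most $C\varrho L$ for $\varrho\le c/h$. Let $\Gamma_0$ be the union of the vertical lines through the points $f_k(z_0)$, and let
\[
B_0(x)=\sum_kd_k\frac{i(x-f_k(z_0))}{|x-f_k(z_0)|^2}
\]
be its Biot-Savart field. We claim that $j(\tilde u)\to B_0$ in the sense of distributions.

Off $\Gamma_0$ we can write locally $\tilde u=\rho e^{i\theta}$ with $\rho\to1$ uniformly. Also
\[
j(\tilde u)-\nabla\theta=(\rho^2-1)\nabla\theta\to0\quad\text{in }L^1_{loc},
\]
because $\|1-\rho^2\|_{L^2}\le C\tilde\ep L^{1/2}$ on bounded sets. So every limit of $J\tilde u$ given by (F2) is supported in $\Gamma_0$. By the constancy theorem and the degree condition in (C1), it is $\pi d_k$ times the $k$-th line, summed over $k$.

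We now use a Hodge decomposition, as in \cite{BBO,PS}. A smooth compactly supported field $V$ can be written as $V=\curl Z+\nabla\eta$, where $Z=\curl(-\Delta)^{-1}V$. Both $Z$ and $\eta$ are $O(|p|^{-2})$, with gradients $O(|p|^{-3})$. Multiply $Z$ and $\eta$ by $\chi_h=\chi(Ch|p|)$ for a large constant $C$. Since $\dv j(\tilde u)=0$,
\[
\int j(\tilde u)\cdot V=2\int J\tilde u\cdot\chi_hZ+O\Big(h^3\int_{B_{c/h}}|j(\tilde u)|\Big).
\]
The last term is $o(1)$ by \eqref{jL1}. Split $\chi_hZ$ into dyadic pieces. By (F2) and scaling, the piece supported where $|p|$ is comparable to $\varrho$ contributes at most $C/\varrho$. So we may pass to the limit, and we obtain
\[
\int j(\tilde u)\cdot V\to2\pi\sum_kd_k\int Z_3(f_k(z_0),t)\,dt=\int B_0\cdot V .
\]

\medskip
{\bf Step 3.} (\emph{Strong convergence.}) Consider a ball whose closure misses $\Gamma_0$. There $\dv(\rho^2\nabla\theta)=0$ and $\rho\to1$ uniformly. Interior $L^4$ estimates for small perturbations of the Laplacian give $\|\nabla\theta\|_{L^4}\le CL^{1/2}$ on smaller balls. Also $\|1-\rho^2\|_{L^4}^4\le C\tilde\ep^2L$.

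Hence $\Delta\theta=\dv((1-\rho^2)\nabla\theta)$ with $(1-\rho^2)\nabla\theta\to0$ in $L^2$. So $\theta$ is a harmonic function plus a term that tends to $0$ in $H^1$. By Step 2, $\nabla\theta\to B_0$ in $L^2_{loc}$.

Next, multiply the equation $\Delta\rho+\tilde\ep^{-2}(1-\rho^2)\rho=\rho|\nabla\theta|^2$ by $1-\rho$ times the square of a cutoff. This shows that $|\nabla\rho|^2+\tilde\ep^{-2}(1-\rho^2)^2\to0$ in $L^1_{loc}$. Therefore the stress-energy tensor of $\tilde u$ converges in $L^1_{loc}(\R^3\setminus\Gamma_0)$ to
\[
\mathsf T_0=\tfrac12|B_0|^2\,\mathrm{Id}-B_0\otimes B_0 .
\]
As the sequence $z_\ep$ was arbitrary, this convergence is locally uniform with respect to the height at which we rescale.

\medskip
{\bf Step 4.} (\emph{The balance of forces.}) Fix $j$ and a short interval $I_0\subset I$. Choose $\phi\in C_c^\infty(\C)$ that equals $1$ near $f_j(\bar I_0)$ and vanishes near $f_k(\bar I_0)$ for $k\ne j$. For $g\in C_c^\infty(I_0)$ and a unit vector $e\in\R^2$, test $\dv\mathsf T=0$ with the field
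\[
\phi(x/h)\big(g(z)e,\;-g'(z)\,e\cdot x\big).
\]
The terms containing $\phi\,g'\,\mathsf T(e,e_3)$ cancel. After multiplication by $h$ we are left with
\[
-\frac1L\int\phi\,g''\,\frac{e\cdot x}h\,\mathsf T_{zz}+\int g\,\mathsf T(e,\nabla\phi)-\int g'\,(e\cdot x)\,\mathsf T(e_3,\nabla\phi)=0,
\]
where $\phi$ and $\nabla\phi$ are evaluated at $x/h$.

By \eqref{tension}, the first term tends to $-\pi\int g''\,e\cdot f_j\,dz$. By Step 3, the third term is $O(h)$, and the second tends to $\int g(z)\int_\C\mathsf T_0(e,\nabla\phi)\,dx\,dz$, with $\mathsf T_0$ computed at height $z$. Away from the points $f_k(z)$, the tensor $\mathsf T_0$ is divergence free. So the inner integral is minus its flux through a small circle about $f_j(z)$. Expanding $B_0$ at that point, we find
\[
\int_\C\mathsf T_0(e,\nabla\phi)\,dx=-2\pi\sum_{k\ne j}d_jd_k\frac{e\cdot(f_j-f_k)}{|f_j-f_k|^2}.
\]
Thus \eqref{nbody} holds in the sense of distributions. Since $f$ is continuous and collision-free, it is smooth. This completes the proof of Theorem \ref{T.local}. \qed

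\appendix
\section{Some nondegenerate solutions}\label{App}

\begin{example}[Two filaments in $\R^3$]\label{ex1}
Let $d_1=d_2=1$ and $f=(g,-g)$, so that $g''=-g/|g|^2$. A noncircular orbit with nonzero angular momentum satisfies $g(z+\ell)=e^{i\alpha}g(z)$, where $\ell$ is the period of $|g|$. Up to rotations, shifts in $z$ and the scaling $g\mapsto\lambda g(\cdot/\lambda)$, such orbits depend on one shape parameter $\mu$. We may take $\mu$ to be the angular momentum at a fixed energy. The angle $\alpha(\mu)$ is analytic. By Castelli \cite{Cas} it is strictly monotone for $\mu>0$, with values between $\pi$ and $\sqrt2\,\pi$.

Every solution $\dot g$ of the linearized equation is a derivative of this four-parameter family, and it satisfies
\[
e^{-i\alpha}\dot g(z+\ell)-\dot g(z)=\dot\alpha\,ig-\dot\ell\,g' .
\]
The functions $ig$ and $g'$ are linearly independent, so the left side vanishes only if $\dot\alpha=\dot\ell=0$. When $\alpha'(\mu)\ne0$ this forces $\dot\mu=\dot\lambda=0$, and then $\dot g$ is spanned by $ig$ and $g'$. The center of mass contributes nothing, because $e^{i\alpha}\neq1$. So Theorem \ref{T.entire} applies for all $\mu$ outside a discrete set.
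\end{example}

\begin{example}[Any multiplicity along one geodesic]
Suppose that $\Lambda$ is null-homologous and has a parallel normal frame in which $\mathcal R=-\operatorname{diag}(\lambda_1,\lambda_2)$, with constants $\lambda_i>0$. This can be arranged by prescribing the metric near $\Lambda$. Take $n$ sheets, all with $d=1$.

Let $x_1<\dots<x_n$ minimize $\frac{\lambda_1}2\sum x_j^2-\sum_{j\ne k}\log|x_j-x_k|$. Then $f_j=(x_j,0)$ solves $\F(f)=0$. The linearization splits into $\p_s^2-\lambda_1-A$ and $\p_s^2-\lambda_2+A$, where $A\ge0$ is the matrix
\[
(Ag)_j=2\sum_{k\ne j}\frac{g_j-g_k}{(x_j-x_k)^2}.
\]
It is injective when $\lambda_2>\|A\|$.
\end{example}

\begin{example}[An antiparallel pair]
Suppose instead that $\mathcal R=\operatorname{diag}(\mu_1,\mu_2)$, with $\mu_1>0$, $\mu_2\neq0$ and $\mu_2\ne\mu_1$. Take two sheets of opposite degrees, so that the homological condition holds automatically. Then $f_1=-f_2=(\mu_1^{-1/2},0)$ solves $\F(f)=0$. The linearization splits into the operators $\p_s^2+a$ with $a\in\{\mu_1,\mu_2,2\mu_1,\mu_2-\mu_1\}$. It is injective unless the length of $\Lambda$ lies in a discrete set. The resulting solutions have energy density $2\pi$ along $\Lambda$, although their two filaments cancel as currents in the limit.
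\end{example}

Nondegenerate solutions persist under small changes of the metric. So each of the last two examples occurs for an open set of metrics.

\end{document}
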